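# A short proof of the bilinear restriction estimate on ℝ × 𝕋

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of the bilinear estimate of Deng, Di, Fan and Zhao for Schrödinger waves on the cylinder, and we remove the ε-loss from its time interval. The proof uses Plancherel's theorem, van der Corput's lemma and Riesz–Thorin interpolation. It needs no wave packets, induction on scales or ε-removal, and it assumes no restriction or Strichartz estimate.

## 1. Introduction

Let $M=\mathbb R\times\mathbb T$, with frequency space $\Gamma=\mathbb R\times\mathbb Z$.

**Theorem 1.** *Let $5/3<p\le 2$, $R\ge1$ and $T>0$. Let $Q_1,Q_2\subset\Gamma$ be cubes of side $R$ with $\operatorname{dist}(Q_1,Q_2)\sim R$. If $f,g\in L^2(M)$ have Fourier supports in $Q_1,Q_2$ respectively, then*
$$
\|e^{it\Delta}f\; e^{it\Delta}g\|_{L^p(M\times[0,T])}\lesssim E\,\|f\|_2\|g\|_2,
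\qquad E:=R^{\frac{2p-4}{p}}+T^{\frac{3-p}{2p}} .
$$

Implicit constants depend only on $p$ and on the constants in the separation hypothesis.

The two terms of $E$ are equal at $T=T_p:=R^{\frac{4p-8}{3-p}}$. Hence, for all $f,g\in L^2(M)$,
$$
\|e^{it\Delta}P_{Q_1}f\; e^{it\Delta}P_{Q_2}g\|_{L^p(M\times[0,T_p])}\lesssim R^{\frac{2p-4}{p}}\|f\|_2\|g\|_2 . \tag{1}
$$

### Previous results

The main theorem of Deng, Di, Fan and Zhao [3, Theorem 1.1] is (1) for $5/3<p<2$ on the shorter interval $[0,T_pR^{-\varepsilon}]$, with a constant depending on $\varepsilon>0$. (As in [3, Proposition 3.1], separation refers to the distance between the cubes. The estimate fails for overlapping cubes.) The case $p=2$ of (1) follows from the Strichartz estimate of Takaoka and Tzvetkov [9]. Deng [2] proved a related bilinear estimate for $T\ll R^{-1}$.

On $\mathbb R^2$, the bilinear estimate for $p>5/3$ is due to Tao [10], following Wolff's work on the cone [12]. The Euclidean endpoint is treated in preprints of Lee [7] and Yang [13]. All four papers use wave packets and induction on scales.

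The only earlier argument I know for the theorem of [3] is the original one. It constructs periodic wave packets and imports Tao's wave packet estimate as a black box. It then proves an ε-removal lemma on the cylinder, using [9].

### What is new

The proof in §§2–5 dispenses with all of these ingredients, including Tao's theorem. By duality we must bound an operator $V_w$ built from a weight $w$. One change of variables shows that the parts of $V_w$ before and after any given time are almost orthogonal. Choosing the time that halves $\int|w|^{p'}$ gives
$$A^2\le 2^{-2/p'}A^2+CE^2$$
for the best constant $A$, which proves the theorem.

The conclusion is also stronger than that of [3]: it has no ε-loss and holds for every $T$. By the first two examples in [3, Appendix B], both terms of $E$ are necessary when $T\ge R^{-2}$. Section 6, which is not needed for Theorem 1, adds the endpoint $p=5/3$.

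### Tools and credits

We use two textbook facts besides Plancherel's theorem.

* **Van der Corput** [8, Chapter VIII]. If $\psi\in C_c^\infty(\mathbb R)$, and $\phi$ is real and smooth with $|\phi''|\ge\Lambda$ on an interval containing $\operatorname{supp}\psi$, then $|\int e^{i\phi}\psi|\lesssim\Lambda^{-1/2}\|\psi'\|_1$.
* **Riesz–Thorin.** A sesquilinear form with bound $C_2$ on $L^2\times L^2$ and bound $C_\infty$ on $L^\infty\times L^\infty$ has bound $C_2^{2/q}C_\infty^{1-2/q}$ on $L^q\times L^q$, for $2\le q<\infty$.

Several individual devices have precedents. Interpolating an $L^2$ gain for distant interactions against a trivial bound is central to [10, 12]. The operator $V_w$ appears in [4], and the dyadic decomposition in $t-t'$ appears in [6]. Radon-type smoothing estimates like Lemma 2 are used in [11] and, for short times, in [2]. Our passage from integrals to sums is Gallagher's [5]. Halving the mass of a function is the device of Christ and Kiselev [1].

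## 2. The dual problem

Take $\mathbb T=\mathbb R/2\pi\mathbb Z$. Give $\Gamma$ the product of Lebesgue and counting measure, and give $M$ Lebesgue measure divided by $(2\pi)^2$. Then the Fourier transform is unitary and takes products to convolutions. The symbol of $e^{it\Delta}$ is $e^{-it|\xi|^2}$; the opposite convention follows by conjugation. Unlabelled norms are operator norms on $L^2(M)$. Put $q=p'$.

Cutting the cubes into $O(1)$ pieces, we may assume that $Q_2-Q_1\subset B(\eta_0,|\eta_0|/8)$ for some $\eta_0$ with $|\eta_0|\sim R$. We rename $|\eta_0|$ as $R$, so that $R\gtrsim1$. The set $D=\Gamma\cap B(\eta_0,R/4)$ satisfies
$$
|D|\lesssim R^2,\qquad 2\eta\cdot\zeta=\tfrac12\big(|\eta+\zeta|^2-|\eta-\zeta|^2\big)\ge R^2\quad(\eta,\zeta\in D). \tag{2}
$$

Fix a real even function $m\in C_c^\infty(B(0,1/4))$ equal to $1$ on $B(0,1/8)$. Let $P$ be the Fourier multiplier on $M$ with symbol $m((\eta-\eta_0)/R)$. It is convolution with the periodization of a Schwartz function whose $L^1(\mathbb R^2)$ norm is $O(1)$. Thus $P$ has norm $O(1)$ on $L^2$ and on $L^\infty$. It also maps $L^q$ to $L^\infty$, with a norm depending on $R$.

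For a function $a$ on $M\times[0,T]$, extended by zero to other times, define operators on $L^2(M)$ by
$$
W_a(t)=e^{-it\Delta}\,\big(Pa(t)\big)\,e^{it\Delta},\qquad V_a=\int W_a(t)\,dt .
$$
Here the function $Pa(t)$ acts by multiplication, so $\|W_a(t)\|=\|Pa(t)\|_\infty$. In particular
$$
A:=\sup_{\|a\|_q=1}\|V_a\|<\infty .
$$

Let $u=e^{it\Delta}f$ and $v=e^{it\Delta}g$ be the waves in Theorem 1. The product $\bar uv$ has spatial frequencies in $Q_2-Q_1$, so $P(\bar uv)=\bar uv$. Therefore
$$
\langle V_af,g\rangle=\int\langle Pa,\bar uv\rangle\,dt=\iint a\,u\bar v\,dx\,dt .
$$
By duality, $\|uv\|_{L^p(M\times[0,T])}\le A\|f\|_2\|g\|_2$. **It remains to prove that $A\lesssim E$.**

Fix a nonnegative $\chi\in C_c^\infty((\frac12,2))$ with $\sum_{\rho\in2^{\mathbb Z}}\chi(s/\rho)=1$ for $s>0$. For a time scale $\rho>0$, write
$$
\lambda=\rho R^2,\qquad N(\rho)=\min(\lambda,\lambda^{-1/2})+\rho^{1/2}.
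$$

## 3. A kernel estimate

**Lemma 2.** *For all $\rho>0$ and $\tau\in\mathbb R$, the kernel*
$$
K_\tau(\eta,\zeta)=\int\chi(s/\rho)\,e^{is(2\eta\cdot\zeta-\tau)}\,ds
$$
*defines an operator on $L^2(D)$ of norm $O(N(\rho))$.*

*Proof.* Suppose first that $\lambda\le1$ or $\tau\le R^2/2$. Then (2) and the decay of $\hat\chi$ give $|K_\tau|\lesssim\rho(1+\lambda)^{-2}$ on $D\times D$. The norm is therefore at most
$$|D|\sup|K_\tau|\lesssim\lambda(1+\lambda)^{-2}\le N(\rho).$$
From now on assume that $\lambda>1$ and $\tau>R^2/2$.

*An estimate in the plane.* For a function $H$ on $\mathbb R^2$, put
$$
SH(\zeta)=\int\chi(s/\rho)\,e^{-is\tau}H(2s\zeta)\,ds .
$$
The substitution $h(r,\omega)=e^rH(e^r\omega)$ is unitary from $L^2(\mathbb R^2)$ to $L^2(\mathbb R\times\mathbb S^1)$. With $s=\rho e^\sigma$, it turns $S$ into the convolution
$$
h\longmapsto\frac12\int\chi(e^\sigma)\,e^{-i\rho\tau e^\sigma}\,h\big(r+\sigma+\log(2\rho),\omega\big)\,d\sigma .
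$$
At frequency $\gamma$, its multiplier has modulus $\frac12\big|\int\chi(e^\sigma)e^{i(\gamma\sigma-\rho\tau e^\sigma)}d\sigma\big|$. The second derivative of the phase has size $\rho\tau e^\sigma\gtrsim\lambda$, whatever $\gamma$ is. By van der Corput's lemma,
$$
\|SH\|_{L^2(\mathbb R^2)}\lesssim\lambda^{-1/2}\|H\|_{L^2(\mathbb R^2)} . \tag{3}
$$

*Passage to the cylinder.* Let $\|F\|_{L^2(D)}=1$ and $H(x)=\int_DF(\eta)e^{ix\cdot\eta}d\eta$. We must bound the $L^2(D)$ norm of the smooth function
$$\Phi(\zeta):=SH(\zeta)=\int_DK_\tau(\eta,\zeta)F(\eta)\,d\eta.$$
The function $H$ is periodic in $x_2$, with $\|H\|_{L^2(M)}=1$ and $\|\partial_2H\|_{L^2(M)}\lesssim R$.

On the strip $\Sigma=\{\zeta\in\mathbb R^2:|\zeta_2|\le2R+1\}$, the function $\Phi$ depends only on the values of $H$ in a strip $|x_2|\lesssim\rho R$. That strip is covered by $O(L)$ periods, where $L=1+\rho R$. Applying (3) to the restrictions of $H$ and $\partial_2H$ to it gives
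$$
\|\Phi\|_{L^2(\Sigma)}\lesssim\lambda^{-1/2}L^{1/2},\qquad
\|\partial_2\Phi\|_{L^2(\Sigma)}\lesssim\rho R\,\lambda^{-1/2}L^{1/2}.
$$
For the second bound we used $\partial_2\Phi=2\rho\,\tilde S(\partial_2H)$, where $\tilde S$ is defined with $s\chi(s)$ in place of $\chi(s)$ and also satisfies (3).

Now apply the elementary inequality $|\varphi(k)|^2\le\int_k^{k+1}(|\varphi|^2+2|\varphi\varphi'|)$ to $\varphi=\Phi(\zeta_1,\cdot)$. Sum over the integers $|k|\le 2R$ and integrate in $\zeta_1$. We obtain
$$
\|\Phi\|_{L^2(D)}^2\le\|\Phi\|_{L^2(\Sigma)}^2+2\|\Phi\|_{L^2(\Sigma)}\|\partial_2\Phi\|_{L^2(\Sigma)}\lesssim\lambda^{-1}L^2 .
$$
Finally, $\lambda^{-1/2}L=\lambda^{-1/2}+\rho^{1/2}=N(\rho)$. ∎

## 4. Past and future are almost orthogonal

**Lemma 3.** *Let $t_0\in[0,T]$. If $a$ is supported in $M\times[t_0,T]$ and $b$ in $M\times[0,t_0]$, then*
$$
\|V_b^*V_a\|+\|V_bV_a^*\|\lesssim E^2\|a\|_q\|b\|_q .
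$$

*Proof.* The adjoint $V_a^*$ is the operator $V_{\bar a}$ formed with $-\eta_0$ in place of $\eta_0$. So it suffices to bound $V_b^*V_a$. Since $A<\infty$, we may assume by density that $a,b\in L^2\cap L^\infty$.

Let $f,g$ now be arbitrary unit vectors in $L^2(M)$. Then
$$
\langle V_af,V_bg\rangle=\sum_{\rho\in2^{\mathbb Z},\ \rho\le2T}B_\rho(a,b),
$$
where
$$
B_\rho(a,b)=\iint\chi\Big(\frac{t-t'}\rho\Big)\big\langle W_a(t)f,\,W_b(t')g\big\rangle\,dt\,dt' .
$$

*Step 1: the $L^\infty$ bound.* In this integral $t'\le t_0\le t$ and $t-t'\le2\rho$. Both times are therefore within $2\rho$ of $t_0$, and
$$
|B_\rho(a,b)|\lesssim\rho^2\|a\|_\infty\|b\|_\infty . \tag{4}
$$

*Step 2: the $L^2$ bound.* Let $\alpha$ and $\beta$ be the spatial Fourier transforms of $Pa$ and $Pb$. They are square integrable and supported in $D\times[0,T]$. Hence they are integrable, which justifies the uses of Fubini's theorem below. We have
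$$
\widehat{W_a(t)f}(\xi)=\int_De^{it\eta\cdot(2\xi-\eta)}\alpha(\eta,t)\,\hat f(\xi-\eta)\,d\eta ,
$$
$$
\widehat{W_b(t')g}(\xi)=\int_De^{it'\zeta\cdot(2\xi-\zeta)}\beta(\zeta,t')\,\hat g(\xi-\zeta)\,d\zeta .
$$
Take the inner product and substitute $\xi=\mu+\eta+\zeta$, with $\mu\in\Gamma$. This gives the key identity
$$
\big\langle W_a(t)f,W_b(t')g\big\rangle=\int_\Gamma\iint_{D\times D}e^{2i(t-t')\eta\cdot\zeta}\,F_\mu(\eta,t)\,\overline{G_\mu(\zeta,t')}\,d\eta\,d\zeta\,d\mu ,
$$
where
$$
F_\mu(\eta,t)=e^{it\eta\cdot(2\mu+\eta)}\alpha(\eta,t)\,\overline{\hat g(\mu+\eta)},\qquad
G_\mu(\zeta,t')=e^{it'\zeta\cdot(2\mu+\zeta)}\beta(\zeta,t')\,\overline{\hat f(\mu+\zeta)} .
$$
Note that $f$ and $g$ have changed partners. Since they are unit vectors,
$$
\int_\Gamma\|F_\mu\|_2^2\,d\mu=\|\alpha\|_2^2\lesssim\|a\|_2^2,\qquad
\int_\Gamma\|G_\mu\|_2^2\,d\mu=\|\beta\|_2^2\lesssim\|b\|_2^2 .
$$

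By Fourier inversion, $\chi(s/\rho)e^{2is\eta\cdot\zeta}=\frac1{2\pi}\int K_\tau(\eta,\zeta)e^{is\tau}d\tau$. Use this with $s=t-t'$, and write $\tilde F(\eta,\tau)=\int F(\eta,t)e^{it\tau}dt$. Then
$$
B_\rho(a,b)=\frac1{2\pi}\int_\Gamma\int_{\mathbb R}\iint_{D\times D}K_\tau(\eta,\zeta)\,\tilde F_\mu(\eta,\tau)\,\overline{\tilde G_\mu(\zeta,\tau)}\,d\eta\,d\zeta\,d\tau\,d\mu .
$$
Lemma 2, Cauchy–Schwarz in $(\tau,\mu)$ and Plancherel's theorem in time now give
$$
|B_\rho(a,b)|\lesssim N(\rho)\|a\|_2\|b\|_2 . \tag{5}
$$

*Step 3: interpolation.* Regard $B_\rho$ as a sesquilinear form in a function on $M\times[t_0,T]$ and a function on $M\times[0,t_0]$. Interpolating (4) and (5) gives $|B_\rho(a,b)|\lesssim c_\rho\|a\|_q\|b\|_q$, where
$$
c_\rho:=N(\rho)^{\frac2q}\rho^{2-\frac4q}\lesssim R^{4-\frac8p}\min\big(\lambda^{\frac2p},\lambda^{\frac5p-3}\big)+\rho^{\frac3p-1}. \tag{6}
$$
Since $p>5/3$, the exponent $\frac5p-3$ is negative. The exponents $\frac2p$ and $\frac3p-1$ are positive. Summing the geometric series,
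$$
\sum_{\rho\in2^{\mathbb Z},\ \rho\le2T}c_\rho\lesssim R^{4-\frac8p}+T^{\frac3p-1}\le E^2 . \qquad∎
$$

## 5. Proof of Theorem 1

Bounded operators $X,Y$ on a Hilbert space satisfy the following two-term almost orthogonality inequality:
$$
\|X+Y\|^2\le\max(\|X\|,\|Y\|)^2+\|YX^*\|+2\|Y^*X\| . \tag{7}
$$
To see this, put $\kappa=\max(\|X\|,\|Y\|)^2+\|YX^*\|$. Expanding the square gives
$$\|X^*g+Y^*h\|_2^2\le\kappa\,(\|g\|_2^2+\|h\|_2^2).$$
The adjoint of $(g,h)\mapsto X^*g+Y^*h$ is $f\mapsto(Xf,Yf)$, so $\|Xf\|_2^2+\|Yf\|_2^2\le\kappa\|f\|_2^2$. Adding the cross term $2\operatorname{Re}\langle Y^*Xf,f\rangle$ proves (7).

Now let $\|w\|_{L^q(M\times[0,T])}=1$. By continuity there is a time $t_0$ such that $a=w1_{t>t_0}$ and $b=w1_{t\le t_0}$ both have $L^q$ norm $2^{-1/q}$. Then $\|V_a\|,\|V_b\|\le2^{-1/q}A$. By (7) and Lemma 3,
$$
\|V_w\|^2=\|V_a+V_b\|^2\le2^{-2/q}A^2+CE^2 .
$$
Taking the supremum over $w$ gives $A^2\le2^{-2/q}A^2+CE^2$. Since $A$ is finite and $2^{-2/q}<1$, we conclude that $A\lesssim E$.

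This proves Theorem 1, and with it (1) and [3, Theorem 1.1]. ∎

## 6. Complements

### The endpoint

A finer splitting of the time interval gives the endpoint, which in [3] is stated only with a loss of $R^\varepsilon$.

**Proposition 4.** *Theorem 1 also holds for $p=5/3$.*

We use the Cotlar–Stein lemma [8, Chapter VII]: for finitely many bounded operators $X_i$ on a Hilbert space,
$$
\Big\|\sum_iX_i\Big\|\le\sup_i\sum_j\max\big(\|X_i^*X_j\|,\|X_iX_j^*\|\big)^{1/2}.
$$

*Proof.* Now $q=5/2$. Sections 2 and 3 and the estimates (5) and (6) remain valid, and (6) gives $c_\rho\lesssim E^2$ for $\rho\le2T$.

Suppose that $\|a\|_q,\|b\|_q\le1$, and that $a,b$ are supported in time intervals $I,J$ at distance $d>0$. By symmetry, assume that $I$ is the later interval. Then (4) holds with $|I||J|$ in place of $\rho^2$, so interpolation gives
$$|B_\rho(a,b)|\lesssim c_\rho\big(|I||J|/\rho^2\big)^{1/5}.$$
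Only scales $d/2\le\rho\le2T$ contribute. Hence
$$
\|V_b^*V_a\|+\|V_bV_a^*\|\lesssim E^2\big(|I||J|/d^2\big)^{1/5}. \tag{8}
$$

Given $\|w\|_q=1$, cut $[0,T]$ into $32$ intervals on each of which $w$ has $L^q$ norm $32^{-2/5}=1/4$. Cut each of these intervals, of length $\ell$ say, at the points at distance $2^{-j}\ell$ from either endpoint, for all $j\ge1$.

Every resulting piece $I$ has two neighbours, each of length at least $|I|/2$. Thus distinct non-neighbouring pieces $I,J$ are at distance at least $\frac12\max(|I|,|J|)$. At most $64$ pieces have length in any given range $[2^k,2^{k+1})$.

Apply the Cotlar–Stein lemma to finite families of the operators $V_{w1_I}$. We may pass to the limit, because $\sum_Iw1_I$ converges to $w$ in $L^q$ and $A<\infty$. For $I$ and its two neighbours, use that each operator has norm at most $A/4$. For all other pieces, use (8). The result is
$$
\|V_w\|\le\frac34A+CE\,\sup_I\sum_J\left(\frac{\min(|I|,|J|)}{\max(|I|,|J|)}\right)^{1/10}\le\frac34A+C'E .
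$$
Therefore $A\le4C'E$. ∎

### Euclidean space

The argument of §§2–5 also proves Tao's theorem [10] on $\mathbb R^n$, $n\ge2$, in the range $\frac{n+3}{n+1}<p\le2$. Scale so that $R=1$. In Lemma 2, use the unitary substitution $h(r,\omega)=e^{nr/2}H(e^r\omega)$ and omit the passage to the cylinder. This gives the lemma with $N(\rho)=\min(\rho,\rho^{-(n-1)/2})$. The sum of $N(\rho)^{2/q}\rho^{2-4/q}$ over all dyadic $\rho$ then converges when $2\le q<\frac{n+3}2$. The rest of the proof is unchanged and gives a bound independent of $T$.
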